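# Conway mutation and integral Khovanov homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kotelskiy, Watson and Zibrowius conjectured that integral reduced Bar-Natan homology, and integral reduced and unreduced Khovanov homology, are invariant under component-preserving Conway mutation. We disprove this for all three theories. For Bar-Natan homology the counterexample is a pair of knots, which are also distinguished by the integral Rasmussen invariant. For Khovanov homology the counterexamples are links, which are distinguished by odd torsion.

## 1. Introduction

### 1.1. Mutation invariance

Khovanov homology with $\mathbb F_2$ coefficients is mutation invariant, by work of Bloom [Bl] and Wehrli [We10]. Over $\mathbb Q$, it can change under mutations that do not preserve link components [We03].

Using immersed curves, Kotelskiy, Watson and Zibrowius proved that mutation preserves $\widetilde{BN}(L;\mathbb F_2)$, and that it preserves Rasmussen's invariant over every field [KWZ19]. They recently showed that component-preserving mutation preserves $\widetilde{Kh}(L;\mathbf k)$ for every field $\mathbf k$, if the basepoint lies on a component meeting the Conway sphere [KWZ26]. These results support the following conjecture.

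**Conjecture** [KWZ19, Conjecture 9.14]. *Component-preserving mutation preserves $\widetilde{BN}(L;\mathbb Z)$, $\widetilde{Kh}(L;\mathbb Z)$ and $Kh(L;\mathbb Z)$. In particular, all three are mutation invariants of knots.*

### 1.2. Counterexamples

**Theorem 1.1.** *There are mutant knots $K$ and $K'$ such that $\widetilde{BN}(K;\mathbb Z)$ and $\widetilde{BN}(K';\mathbb Z)$ are not isomorphic as bigraded $\mathbb Z[H]$-modules. They are distinguished by Schütz's integral Rasmussen invariant [Sc].*

**Theorem 1.2.** *For every sufficiently large prime $p$ there are mutant links $L$ and $L'$ with*
$$\widetilde{Kh}(L;\mathbb Z_{(p)})\not\cong\widetilde{Kh}(L';\mathbb Z_{(p)})$$
*as bigraded groups. The basepoint and all four points on the Conway sphere lie on one component, so the mutation is component-preserving. Such pairs also exist for $Kh$ and for $\widetilde{BN}$.*

Thus neither the theorem on Rasmussen invariants in [KWZ19] nor the mutation theorem of [KWZ26] extends to integer coefficients. By the latter theorem, the links in Theorem 1.2 have the same reduced homology over every field. Only the orders of the torsion summands change.

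The idea is as follows. For a sum of two twist regions, a map that undoes the mutation involves a sign, and this sign is dictated by the shorter region. We replace one region by a tangle whose effective length depends on the field. Over the integers, no choice of sign then works.

### 1.3. Relationship to other work

We work in the framework of [KWZ19]. The cable tangles of Section 3 and the field dependence of their invariants were studied by Lewark and Zibrowius [LZ]; Lemmas 3.1 and 3.3 are algebraic versions of their analysis. The comparison of two band moves in Section 4 was suggested by work of Hayden and Sundberg [HS] and of Wang [Wa]. Section 5 uses the connected sums of Mukherjee and Schütz [MS] and Rozansky's infinite twists [Ro]. Sano has shown that an additional operator on Khovanov homology can distinguish mutants [Sa].

Two published computations enter the proofs.

* **(C1)** Some twisted Whitehead double of $T(3,4)$ has $s^{\mathbb Q}\ne s^{\mathbb F_3}$ [Sc, Section 1].
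* **(C2)** Let $L_3$ be the two-component closure of $(\sigma_1\sigma_2\sigma_3)^4\sigma_1\sigma_2$. Then $Kh(L_3;\mathbb Z_{(3)})$ vanishes above homological degree 9, and in degree 9 it is $\mathbb Z_{(3)}[X,X']/(X^2,X'^2,3X-X')$. Here $X$ and $X'$ are the basepoint actions of the two components [MS, Lemma 4.1].

### 1.4. What remains open

Our examples depend on large parameters, and we do not give diagrams. The links in Theorem 1.2 have several components, and the proof needs them. We do not decide whether the groups $Kh(K;\mathbb Z)$ and $\widetilde{Kh}(K;\mathbb Z)$ are mutation invariants of *knots*. Nor do we decide the conjecture for unreduced homology over $\mathbb Q$.

## 2. Algebraic preliminaries

Throughout, the coefficient ring $R$ is a subring of $\mathbb Q$ or a field, and $\frac12\in R$.

### 2.1. Complexes of 4-ended tangles

Let $\bullet$ and $\circ$ be the horizontal and vertical crossingless tangles. The algebra $\mathcal B$ of [KWZ19] is generated by saddles $S$ between them and by loops $D_\bullet,D_\circ$, subject to $DS=SD=0$. Put
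$$x=D_\circ,\qquad y=S^2,\qquad z=D_\bullet,\qquad H=x+z-y.$$
The elements $x,y,z$ are central, have quantum degree $-2$, and have pairwise product zero. We denote a tangle and its complex over $\mathcal B$ by the same letter, and its mirror by a star. Bidegrees are written $(h,q)$. We use the following facts.

* **Pairing** [KWZ19, Proposition 4.31]. Up to a grading shift, $\operatorname{Mor}(T_1,T_2)$ is the reduced Bar-Natan complex of the link obtained by gluing $T_1^*$ to $T_2$. Its quotient by $H$ computes $\widetilde{Kh}$. For a knot, inverting $H$ gives homology $R[H^{\pm1}]$.
* **Mutation** [KWZ19, Theorem 9.8]. Rotating $T$ about the vertical axis replaces its complex by $\varphi T$, where $\varphi$ fixes $S$ and $z$ and sends $x$ to $-x$.
* **Normal form** [KWZ19, Theorem 1.5]. Over a field, every complex is homotopy equivalent to the complex of a multicurve. Along an arc, arrows are labelled alternately by positive powers of $S$ and of $D$.
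* **Extension** [KWZ26]; see also [MG]. Over a field, the complex of a tangle extends over an $A_\infty$-deformation of $\mathcal B$ with parameter $U$. The only higher products whose value is $\pm U$ times an idempotent are $\mu_4(S,D,S,D)$ and $\mu_4(D,S,D,S)$.

The extension passes to the normal form by homological perturbation. The coefficient of $U$ in its structure relation gives the one consequence we need:

> **(E)** If a directed path of four arrows in an arc is labelled $D,S,D,S$, then a directed path labelled $S,D,S,D$ starts at the same generator.

### 2.2. Dots

Each point of a diagram defines a chain map $X$, its *dot*, given by attaching a handle and dividing by 2. The square $t=X^2$ is independent of the point. Moving a dot through a crossing changes its sign, up to homotopy [BN, HN]. At the basepoint, $H=-2X$. On $\circ$, the left and right dots are $(y\mp x)/2$. On $\bullet$, the top and bottom dots are $(y\mp z)/2$.

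Let $C(L)$ be the Bar-Natan complex of a pointed link. It is free over $R[X]$ for each dot $X$. The quotients $C(L)/t$ and $C(L)/X$ compute $Kh$ and $\widetilde{Kh}$, and connected sum is the tensor product over $R[X]$. We write $K(a)$ for the cone of $a$. Up to shifts of the summands, the trefoil has complex $R[X]\oplus K(X)$.

### 2.3. Twist tangles

Write $T+T'$ for the horizontal sum of two tangles, and $T\cdot T'$ for $T$ stacked on top of $T'$. By [KWZ19, Example 4.27], the tangle with $n\geq 1$ vertical half twists of the appropriate sign has complex
$$W_n=\big[\,w_0\to\cdots\xrightarrow{\,y\,}w_{n-2}\xrightarrow{\,z\,}w_{n-1}\xrightarrow{\,S\,}w_n\,\big].$$
The labels $y$ and $z$ alternate, so for odd $n\ge3$ the first one is $y$. For $j<n$, the generator $w_j$ is a $\bullet$ in bidegree $(j,2j)$. The generator $w_n$ is a $\circ$ in bidegree $(n,2n-1)$.

Let $J_n$ be the quotient complex spanned by $w_0,\dots,w_{n-1}$. The projection $\rho_n\colon W_n\to\bullet$ onto $w_0$ generates $H_*\operatorname{Mor}(W_n,\bullet)=R[H]$.

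In a sum $W_b+W_n$, let $e_{ij}$ be the generator $w_i+w_j$. Arrows from the second summand carry the sign $(-1)^i$. By Section 2.2, a label $y$ from the left summand acts on a $\circ$ of the right summand as $y-x$. A label $y$ from the right summand acts on a $\circ$ of the left summand as $y+x$. In both cases $z$ acts as zero.

Suppose that, in some range of degrees, all $\bullet$-generators of two complexes have bidegree $(h,2h)$ and all $\circ$-generators have bidegree $(h,2h-1)$. On $\bullet$-generators the differential is then $y\tau+z\sigma+Ss$, for constant matrices $\tau,\sigma,s$. A chain map of bidegree $(0,0)$ consists of a constant matrix $\Phi$ and a term $S\kappa$ from $\circ$-generators to $\bullet$-generators. Comparing coefficients on $\bullet$-generators gives
$$\Phi\sigma=\sigma\Phi,\qquad \Phi s=s\Phi,\qquad \tau\Phi=\Phi\tau+\kappa s. \tag{1}$$
In particular, $\Phi$ preserves $\ker s$ and commutes with $\tau$ there.

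## 3. Mutant knots

### 3.1. Cable tangles

Let $T_J$ be the blackboard 2-cable of a vertical long knot $J$. Put $\Gamma=T_J\cdot W_k$, where $k$ is large and odd.

**Lemma 3.1.**

1. *Both $\operatorname{Mor}(\Gamma,\bullet)$ and $\operatorname{Mor}(\bullet,\Gamma)$ have homology $R[H]$.*
2. *Up to homotopy and a grading shift, $\Gamma$ agrees with $W_k$ in homological degrees at most 4.*
3. *Over a field $\mathbf k$, the normal form of $\Gamma$ contains the generators and arrows of $W_n$, for an odd integer $n=n_{\mathbf k}(\Gamma)\ge3$. The only other arrow that can meet these generators is a power of $x$ at $w_n$.*

*Proof.* The closures in (1) are unknots.

The complex $\Gamma$ is a chain of $k$ copies of $T_J\cdot\bullet\simeq\bullet$, followed by $T_J$. Each strand of $T_J$ meets an even number of crossings, so the maps between consecutive copies of $\bullet$ are still $y$ and $z$. There are no longer arrows between these copies, for degree reasons. This proves (2). The homology of $\operatorname{Mor}(\Gamma,\bullet)$ is generated by the projection onto $w_0$, so it lies in degree 0.

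For (3), follow the arc starting at $w_0$. Let $w_0\to\dots\to w_j$ be its longest initial segment with forward arrows labelled $y,z,y,\dots$. Let $a'$ be the last label, and let $a$ be the other one of $y,z$.

If the next arrow points into $w_j$, then $w_{j-1}\xrightarrow{a'}\bullet$ is a cycle in $\operatorname{Mor}(\Gamma,\bullet)$ that is not a boundary. This contradicts (1). Otherwise $w_j\xrightarrow{a}\bullet$ is a cycle, and so must be a boundary. Hence there is a next arrow and its label divides $a$. By maximality, this label is $S$ and $j$ is even. ∎

We fix the grading given by (2). Modulo $x$, there is a splitting
$$\Gamma\simeq W_n\oplus\Gamma'. \tag{2}$$
Morphisms to and from $\bullet$ do not involve $x$. So $\operatorname{Mor}(\Gamma',\bullet)$ and $\operatorname{Mor}(\bullet,\Gamma')$ are acyclic. By Krull–Schmidt, this characterizes $n$.

Stacking $\Gamma$ on the clasp $[\bullet\xrightarrow{S}\circ\xrightarrow{x}\circ]$ gives
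$$\Gamma^+=\big[\,\Gamma\cdot\bullet\longrightarrow\Gamma\xrightarrow{\ x\ }\Gamma\,\big].$$
We grade $\Gamma^+$ so that the inclusion of the last copy of $\Gamma$ has bidegree $(0,0)$. Modulo $x$, this copy is a direct summand. When we refer to generators $w_j$ of $\Gamma^+$, we mean those of the last copy.

Let $V=W_b$ with $b\ge3$ odd. Consider the complexes
$$\operatorname{Mor}(W_m,\Gamma^+)\ \ (m\text{ odd}),\qquad \operatorname{Mor}(V+\Gamma,V+\Gamma^+),\qquad \operatorname{Mor}\big(V+\Gamma,\varphi(V+\Gamma^+)\big).$$
In each case the two tangles connect their ends differently, so these are complexes of knots. For a morphism $\Phi$, let $\lambda(\Phi)\in R[z]$ be its component between the initial generators ($w_0$ or $e_{00}$), with $y$ set to zero.

**Lemma 3.2.** *In each case, $\lambda$ identifies the homology, with $H$ inverted, with $R[z^{\pm1}]$.*

*Proof.* The ring $R[z^{\pm1}]$ is a direct factor of $\mathcal B[H^{-1}]$, on which $S=x=0$ and $H=z$. Over this factor, the initial generators split off from source and target. So $\lambda$ is the projection onto a direct summand of the localized complex, whose homology is free of rank one. ∎

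### 3.2. Dependence on the field

The complex $\operatorname{Mor}(W_m,\Gamma^+)$ belongs to a twisted Whitehead double $K_m$ of $J$.

**Lemma 3.3.** *There is an integer $c_m$, independent of $\mathbf k$, such that $s^{\mathbf k}(K_m)=c_m$ if $m\le n_{\mathbf k}$, and $s^{\mathbf k}(K_m)=c_m-2$ if $m>n_{\mathbf k}$.*

*Proof.* The invariant $s^{\mathbf k}$ is the largest quantum degree of a non-torsion class. There is always the cycle $w_0\xrightarrow{z}w_0$. By Lemma 3.2, it therefore suffices to show that a cycle of bidegree $(0,0)$ with $\lambda\ne0$ exists if and only if $m\le n$.

*Case $m>n$.* Modulo $x$, such a cycle gives a chain map $W_m\to W_n$. By (1), it sends $w_{n-1}$ to $\lambda w_{n-1}$. Now $sw_{n-1}$ is zero in the source but not in the target. Hence $\lambda=0$.

*Case $m<n$.* Send $w_j\mapsto w_j$ for $j<m$, and $w_m\mapsto Sw_m$.

*Case $m=n$.* The inclusion $\iota\colon W_n\to\Gamma$ is a chain map unless there is an arrow $w_n\xrightarrow{x^r}w'$. If there is one, it suffices to find a chain map $g\colon W_n\to\Gamma$, with a degree shift, such that $g(w_n)=x^{r-1}w'$. Indeed, up to signs, $(g,\iota)$ is then a chain map into the last two terms of $\Gamma^+$.

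For $r\ge2$, let $g$ vanish on the other generators.

For $r=1$, we claim that no arrow leaves $w'$. An arrow labelled $S$ would extend the path $w_{n-2}\to w_{n-1}\to w_n\to w'$ to one labelled $D,S,D,S$. This contradicts (E), as no arrow labelled $S$ leaves $w_{n-2}$. An arrow $w'\xrightarrow{S^j}w''$ with $j\geq2$ would make $\bullet\xrightarrow{S}w''$ or $\bullet\xrightarrow{y}w''$ a non-trivial class in the acyclic complex $\operatorname{Mor}(\bullet,\Gamma')$. This proves the claim.

So $w_n\mapsto w'$ is a chain map on the subcomplex spanned by $w_n$. The obstruction to extending it over $W_n$ lies in $H_*\operatorname{Mor}(J_n,\Gamma')=0$. ∎

**Proposition 3.4.** *There are $J$ and $k$ such that $|n_{\mathbb Q}(\Gamma)-n_{\mathbb F_3}(\Gamma)|\ge6$.*

*Proof.* Start with $T(3,4)$ or its mirror, according to the sign of the clasp. For large $k$, some $K_m$ is the knot in (C1) or its mirror. By Lemma 3.3, the odd integers $n_{\mathbb Q}$ and $n_{\mathbb F_3}$ differ.

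Now replace $\Gamma$ by $\Gamma\cdot\Gamma\cdot\Gamma$, which is the cable tangle of $J\#J\#J$ with $3k$ twists. Stacking is well defined modulo $x$. So by (2), the new complex has the summand $W_n\cdot W_n\cdot W_n\simeq W_{3n}$ modulo $x$. Thus both integers are multiplied by 3. ∎

### 3.3. Two signs

Let $\Phi\colon V+\Gamma\to\varphi(V+\Gamma^+)$ be a chain map of bidegree $(0,0)$. Put $\lambda=\lambda(\Phi)$, and let $\mu$ be the coefficient of $e_{01}$ in $\Phi(e_{01})$.

Over a field, these two numbers are unchanged by passing to the normal form of $\Gamma$. This is because a homotopy equivalence acts on $w_0,w_1,w_2$ by a single scalar.

**Lemma 3.5.** *Work over a field $\mathbf k$ and put $n=n_{\mathbf k}(\Gamma)$. If $n<b$, then $\mu=\lambda$. If $n>b$, then $\mu=-\lambda$.*

*Proof.* Let $\omega_\ell=\cdots\sigma\tau\sigma$ be the alternating word of length $\ell$ in which $\sigma$ is applied first.

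*Suppose $n<b$.* Discard the last generator of $V$, reduce modulo $x$, and use (2). We obtain an endomorphism $\Phi$ of $J_b+W_n$ that commutes with the differential in degrees at most $n$. Here $\ker s$ is spanned by the $e_{ij}$ with $j\le n-2$.

For $1\le\ell\le n-2$, the element $\omega_\ell e_{10}$ only involves generators with $j\le\ell-1$, so it lies in $\ker s$. By (1),
$$\omega_{n-2}\Phi e_{10}=\Phi\,\omega_{n-2}e_{10}\in\ker s.$$
On the other hand, $\omega_{n-2}e_{01}$ contains $e_{0,n-1}$ with coefficient 1. Hence $\Phi e_{10}$ has no $e_{01}$-component. Since
$$\Phi(e_{10}+e_{01})=\Phi\tau e_{00}=\lambda(e_{10}+e_{01}),$$
we obtain $\mu=\lambda$.

*Suppose $n>b$.* Project $\Gamma^+$ onto $J_n$, which is a chain map over $\mathcal B$. Restrict the source to the $e_{ij}$ of degree at most $b+1$. Now $\ker s$ is spanned by the $e_{ij}$ with $i\le b-2$.

The previous argument, with the two indices exchanged, shows that $\Phi e_{01}=\mu e_{01}$. Applying (1) repeatedly to
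$$e_{b0}=s\,\omega_{b-2}\tau e_{00},\qquad e_{b1}=s\,\omega_{b-2}\tau e_{01},$$
we find that the constant part of $\Phi$ multiplies $e_{b0}$ by $\lambda$ and $e_{b1}$ by $\mu$. The arrow $e_{b0}\to e_{b1}$ is labelled $-(y+x)$ in the source and $-(y-x)$ in the target. Comparing coefficients of $x$ gives $\mu=-\lambda$. ∎

*Proof of Theorem 1.1.* Take $\Gamma$ as in Proposition 3.4, and choose an odd $b$ strictly between $n_{\mathbb Q}$ and $n_{\mathbb F_3}$. Let $K$ and $K'$ be the mutant knots with complexes
$$\operatorname{Mor}(V+\Gamma,V+\Gamma^+)\qquad\text{and}\qquad\operatorname{Mor}\big(V+\Gamma,\varphi(V+\Gamma^+)\big).$$
The grading shift is the same for both. Work over $\mathbb Z_{(3)}$.

For $K$, the inclusion $\Gamma\to\Gamma^+$ gives a cycle of bidegree $(0,0)$ with $\lambda=1$.

For $K'$, consider any cycle of bidegree $(0,0)$. By Lemma 3.5, $\mu=\lambda$ holds over one of $\mathbb Q$ and $\mathbb F_3$, and $\mu=-\lambda$ holds over the other. Hence $2\lambda\equiv0\pmod 3$, so $\lambda$ is not a unit.

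By Lemma 3.2, a class in this bidegree generates the localized homology of $K$, and no such class does so for $K'$. The modules are therefore not isomorphic.

The integral Rasmussen invariant is the associated graded of the quantum filtration on the group $\mathbb Z$ obtained by setting $H=1$. Localized at 3, it is concentrated in this quantum degree for $K$, and it is not for $K'$. ∎

## 4. Mutation and basepoint actions

In this section we work over a field of characteristic different from 2.

### 4.1. A belt

The tangle $W_2+W_2^*$ has one closed component $c$. Let $X_c$ be the dot at the upper point where the two summands meet.

**Lemma 4.1.** *Up to shifts, $W_2+W_2^*\simeq W_2^*\oplus W_2$. The component $g\colon W_2^*\to W_2$ of $X_c$ induces an isomorphism on $H_*\operatorname{Mor}(-,\bullet)$. Up to homotopy, the other three components are sums of chain maps multiplied by dots at the tangle ends.*

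*Proof.* Write $W_2=[a_0\to a_1\to a_2]$ and $W_2^*=[b_0\xrightarrow{S}b_1\xrightarrow{z}b_2]$. The term $a_2b_0$ contains a circle. Deloop it, and cancel the two resulting generators against $a_1b_0$ and $a_2b_1$. With $u=a_0b_2+a_1b_1$ and $u'=a_0b_2-a_1b_1$, what remains is
$$\big[a_0b_0\xrightarrow{S}a_0b_1\xrightarrow{z}u\big]\ \oplus\ \big[u'\xrightarrow{2z}a_1b_2\xrightarrow{S}a_2b_2\big].$$
On $a_0b_2$, the map $X_c$ is the top dot $(y-z)/2$. On $a_1b_1$, the cancellation adds a term $-S^2$ passing through the circle, which gives $-(y+z)/2$. Hence the off-diagonal components are $u\mapsto\frac y2u'$ and $u'\mapsto\frac y2u$.

The first of these pulls $\rho_2$ back to $u\xrightarrow{y/2}\bullet$, which generates $H_*\operatorname{Mor}(W_2^*,\bullet)$. The second is a multiple of the chain map $u'\mapsto u$ by $y$, and $y$ is the sum of the dots at two opposite ends. Finally, the endomorphisms of a rational tangle are generated by the dots at its ends, since they compute the homology of the two-component unlink. This covers the diagonal components. ∎

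Put $B=(W_2+W_2^*)\cdot W_3$. Up to shifts, $B\simeq W_1\oplus W_5$. Capping off absorbs the extra twists, so the induced map $g\colon W_1\to W_5$ satisfies
$$\rho_5\,g\simeq\text{unit}\cdot\rho_1. \tag{3}$$

### 4.2. Two lines

From now on $V=W_3$ and $Y=V+W_1$. Let $L_0$ and $L_0'$ be the mutant links with complexes
$$\operatorname{Mor}(V+B,\;Y+B^*)\qquad\text{and}\qquad\operatorname{Mor}\big(V+B,\;\varphi(Y+B^*)\big).$$
Each has a main component, which contains the basepoint and all four tangle ends, and two belts $c$ and $c'$. The dots $X_c$ and $X_{c'}$ act on the reduced Khovanov homology $\mathcal H$ of either link. They define the Koszul complex
$$\mathcal H\longrightarrow\mathcal H\oplus\mathcal H\longrightarrow\mathcal H,$$
which we bigrade as an iterated mapping cone.

**Proposition 4.2.** *At least one of $X_c$, $X_{c'}$ and the Koszul differential has, in some bidegree, different ranks for $L_0$ and $L_0'$.*

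*Proof.* We have $\mathcal H=\bigoplus_{i,j\in\{1,5\}}\mathcal H_{ij}$, up to shifts. For $L_0$, the summand $\mathcal H_{ij}$ is the reduced homology of $\operatorname{Mor}(V+W_i,Y+W_j^*)$. For $L_0'$, we apply $\varphi$ to the target.

Dots on the main component act as zero on $\mathcal H$. By Lemma 4.1, $X_c$ therefore consists of the maps $\mathcal H_{5j}\to\mathcal H_{1j}$ induced by $g$. Likewise $X_{c'}$ consists of the maps $\mathcal H_{i5}\to\mathcal H_{i1}$ induced by $g^*$.

We have $Y+W_1^*\simeq V=\varphi V$. Since $Y$ is rational, there is also a homotopy equivalence $\psi\colon Y\to\varphi Y$ of bidegree $(0,0)$.

*Step 1: $\mathcal H_{51}$ and $\mathcal H_{15}$ vanish in positive homological degrees and have dimension at most one in bidegree $(0,0)$.*

The complex $\operatorname{Mor}(V+W_5,V)$ is filtered. Its pieces are copies of $\operatorname{Mor}(V,V)$ shifted by $0,-1,\dots,-4$, and a copy of $\operatorname{Mor}(V+\circ,V)$ shifted by $-5$. The homology of $\operatorname{Mor}(V,V)$ lies in degree 0, and in bidegree $(0,0)$ it is spanned by the identity. The last piece lies in negative degrees, because $V$ has length 3. So the claim holds for $\mathcal H_{51}$, and bidegree $(0,0)$ is spanned by $V+\rho_5$.

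The same argument applies to $\operatorname{Mor}(Y,Y+W_5^*)$, as $Y$ has length 4. The spanning element is $Y+\rho_5^*$ for $L_0$, and $\varphi(Y+\rho_5^*)\psi$ for $L_0'$.

*Step 2: the images $\ell$ and $\ell'$ of these two spaces in $\mathcal H_{11}$ are lines. They coincide for $L_0$ and are distinct for $L_0'$.*

Put $f=V+\rho_1\colon Y\to V$. By (3), $\ell$ is spanned by $f$ for both links.

The functor $W_1+(-)$ is invertible. So $W_1+\rho_1^*\colon W_1\to\bullet$ is a non-zero multiple of $\rho_1$. By the mirror of (3), $\ell'$ is thus spanned by $f$ for $L_0$, and by $\varphi(f)\psi$ for $L_0'$.

The constant coefficients of $e_{00}\to w_0$ and $e_{10}\to w_1$ vanish on boundaries and on multiples of $H$. So they define functionals on $\mathcal H_{11}$. On $f$ they take the values $(1,1)$.

Scale $\psi$ so that $\psi e_{00}=e_{00}$. We follow its constant part along three arrows.

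* The arrow $e_{00}\xrightarrow{S}e_{01}$ shows that $e_{01}$ is fixed.
* The arrow $e_{01}\to e_{11}$ is labelled $y-x$ in $Y$ and $y+x$ in $\varphi Y$. So $e_{11}$ is multiplied by $-1$.
* The arrow $e_{10}\xrightarrow{-S}e_{11}$ shows that $e_{10}$ is multiplied by $-1$.

So on $\varphi(f)\psi$ the functionals take the values $(1,-1)$.

*Step 3: ranks.* Let $\beta$ be the bidegree of $\mathcal H$ containing the two spaces of Step 1, and put $\beta'=\beta+(1,2)$. Write $r$ for the sum of the ranks of $X_c$ and $X_{c'}$ in a given bidegree.

In one total bidegree, the Koszul differential is the direct sum of the maps
$$\mathcal H^\beta\oplus\mathcal H^\beta\to\mathcal H\qquad\text{and}\qquad\mathcal H^{\beta'}\to\mathcal H\oplus\mathcal H.$$
The first has rank $r(\beta)-\dim(\ell\cap\ell')$. By Step 1, both dots vanish on the part of $\mathcal H_{55}$ in bidegree $\beta'$. So the second has rank $r(\beta')$. The total rank is
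$$r(\beta)+r(\beta')-\dim(\ell\cap\ell').$$
By Step 2, the last term differs for the two links. ∎

## 5. Torsion

We now turn the ranks of Proposition 4.2 into numbers of torsion summands. Let $p$ be a large prime, $R=\mathbb Z_{(p)}$ and $A=R[X]/(X^2)$.

### 5.1. Realizable complexes

Consider bounded above complexes of graded free $A$-modules that are finitely generated in each degree. Call such a complex *realizable* if it lies in the smallest class that contains $C(J)/t$ for every pointed link $J$ and is closed under the following operations:

* homotopy equivalences, grading shifts and direct sums;
* complements: if $G\oplus G'$ and $G'$ are in the class, then so is $G$;
* limits: $G$ is in the class if, for every $N$, it agrees with a member in homological degrees at least $-N$.

The unknot and the trefoil show that $A$ and $K(X)$ are realizable.

**Proposition 5.1.** *For every sufficiently large $p$, some non-zero direct sum of shifted complexes $K(p^aX)$, all with $a\ge1$, is realizable.*

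*Proof.* Let $E=C(L_3)$, with dots $X$ and $X'$ on the two components next to the outer region. Statement (C2) holds over $\mathbb Q$, and hence over $\mathbb Z_{(p)}$ for large $p$. Our choice of points may change the sign of $X'$.

Put $k=p-1$. Take the connected sum of $k$ copies of $L_3$, joining the point $X'$ of each copy to the point $X$ of the next. Its complex $C$ has dots $X_0,\dots,X_k$. Join the points $0$ and $k$ by a twist region $W_N^*$, where $N$ is even and $\bullet$ corresponds to the unchanged diagram. As $N\to\infty$, the complexes of these links converge to
$$G_0=\big[\cdots\to C\xrightarrow{X_0-X_k}C\xrightarrow{X_0+X_k}C\xrightarrow{X_0-X_k}C\big].$$
For $1\le i\le k$, let $G_i$ be the cone of $X_i$ on $G_{i-1}$. Then $G_i\simeq G_{i-1}/X_i$. Connected sums with trefoils show that $G_i/t$ is realizable, with respect to any of the dots.

*Step 1: the homology of $G_0/t$ has $p$-torsion.* By right exactness and (C2), its top homology is $A/\big((3^k-1)X\big)$. By Fermat's theorem, $p$ divides $3^k-1$.

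*Step 2: the homology of $G_k$ is torsion-free.* Let $\hat E=E\otimes\Lambda(\theta,\theta')$ be the Koszul complex of $X$ and $X'$. Multiplication $\eta$ by $X\theta-X'\theta'$ squares to zero. It anticommutes with the differential, since $X^2=X'^2$.

Let $u$ have bidegree $(2,-4)$ and put $F=(\hat E[u],d+u\eta)$. The homology of $\hat E$ is finitely generated. So, after inverting finitely many primes, $F$ is homotopy equivalent to a finite free graded complex over the polynomial ring in $u$. Over $\mathbb Q[u]$, such a complex is a sum of free modules and cones $K(u^j)$. The same is then true over $R[u]$ once $p$ is large. This bound on $p$ depends only on $L_3$.

Let $P=R[X_0,X_k]/(X_0^2-X_k^2)$. The complex $G_k$ is the Koszul complex of $X_1,\dots,X_{k-1}$ on $C$, tensored over $P$ with a free resolution of $R$. We may use Tate's resolution [Ta]. This gives
$$G_k\simeq\Big(C\otimes\Lambda(\theta_0,\dots,\theta_k)\otimes R[u^{\pm1}]/uR[u],\ \ d+u\,(X_0\theta_0-X_k\theta_k)\Big).$$

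Identifying $X',\theta'$ in each factor with $X,\theta$ in the next defines a map
$$\hat E^{\otimes_Rk}\to C\otimes\Lambda(\theta_0,\dots,\theta_k).$$
It is a quasi-isomorphism, because $E$ is free over $R[X]$. The sum of the $k$ operators $\eta$ telescopes to $X_0\theta_0-X_k\theta_k$. Hence $G_k$ is quasi-isomorphic to
$$F^{\otimes_{R[u]}k}\otimes_{R[u]}R[u^{\pm1}]/uR[u].$$
A tensor product of free modules and cones $K(u^j)$ is again a sum of such complexes. So the homology is torsion-free.

*Step 3: conclusion.* Let $i$ be minimal such that $G_{i+1}$ has torsion-free homology. Regard $G=G_i$ as a complex over $R[X]$, with $X=X_{i+1}$. Then $G/X$ has torsion-free homology.

The homology of $G/t$ has torsion. For $i=0$ this is Step 1. For $i>0$, the map $t$ is null-homotopic on $G_i$, so $G/t$ is equivalent to two copies of $G_i$. These have torsion by minimality.

After cancellation, $G$ has the form $(Z[X],\,Xe+X^2(\cdots))$, where $Z=H_*(G/X)$ is free over $R$. The relation $d^2=0$ gives $e^2=0$. Putting $e$ in Smith normal form splits $G/t=(Z\otimes A,Xe)$ into copies of $A$, $K(X)$ and $K(p^aX)$ with $a\ge1$. The last type occurs, because there is torsion. Take the complement of the first two types. ∎

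### 5.2. Proof of Theorem 1.2

Choose $p$ so large that Proposition 5.1 holds and that $\widetilde{Kh}(L_0;R)$ and $\widetilde{Kh}(L_0';R)$ are torsion-free. Let $\tilde C$ and $\tilde C'$ be the reduced complexes of these two links. Put
$$h(G,G')=H_*(\tilde C\otimes_AG\otimes_AG'),$$
where the two tensor products use $X_c$ and $X_{c'}$. Define $h'(G,G')$ in the same way from $\tilde C'$.

If $G$ and $G'$ come from pointed links $J$ and $J'$, these groups are the reduced homologies of
$$L_0\#_cJ\#_{c'}J'\qquad\text{and}\qquad L_0'\#_cJ\#_{c'}J'.$$
These links are mutants of the kind described in the theorem. Suppose that their reduced homologies agree for all $J$ and $J'$. The groups are finitely generated in each bidegree, so summands can be cancelled. Hence $h(G,G')\cong h'(G,G')$ for all realizable $G$ and $G'$.

Let $G_+$ be the complex from Proposition 5.1, and let $a$ be the smallest exponent occurring in it. By homological perturbation, $h(K(p^iX),K(p^jX))$ is computed by the Koszul complex of $p^iX_c$ and $p^jX_{c'}$ on $\widetilde{Kh}(L_0;R)$, with one extra differential divisible by $p^{i+j}$. For $i,j\ge a$, the number of summands $\mathbb Z/p^a$ in each bidegree is therefore given by a rank over $\mathbb F_p$:

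| Pair of complexes | Summands $\mathbb Z/p^a$ are counted by |
|---|---|
| $K(p^aX),\ A$ | the rank of $X_c$ |
| $K(p^aX),\ K(p^jX)$ with $j>a$ | two shifted copies of the rank of $X_c$ |
| $K(p^aX),\ K(p^aX)$ | the rank of the Koszul differential |

The same holds with the two belts exchanged. If no factor has exponent $a$, there are no such summands.

The shifts of $K(p^aX)$ in $G_+$ form a non-zero generating series, which is bounded above in homological degree. It is therefore not a zero divisor. Comparing $h$ and $h'$ on $(G_+,A)$ and $(A,G_+)$ shows that $X_c$ and $X_{c'}$ have the same graded ranks for $L_0$ and $L_0'$. Comparing them on $(G_+,G_+)$ then shows the same for the Koszul differential. This contradicts Proposition 4.2 over $\mathbb F_p$.

So there is a mutant pair $L,L'$ with different reduced homology over $R$. For the other two theories, add a trefoil at the basepoint. By Section 2.2, up to grading shifts,
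$$Kh(L\#3_1)\cong Kh(L)\oplus\widetilde{Kh}(L)\oplus\widetilde{Kh}(L),\qquad \widetilde{BN}(L\#3_1)\cong\widetilde{BN}(L)\oplus\widetilde{Kh}(L).$$
Hence each of $Kh$ and $\widetilde{BN}$ distinguishes either $L$ from $L'$, or $L\#3_1$ from $L'\#3_1$. ∎
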